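\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\frakc}{{\mathfrak c}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Attaching handles of every index to\\ Poincar\'e-Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that handles of any index up to $n$ can be attached to a weakly nondegenerate Poincar\'e-Einstein manifold of dimension $n+1\geq5$, with an arbitrarily small change of the metric away from the handles. It follows that every compact connected manifold with nonempty boundary, of dimension at least five, carries a Poincar\'e-Einstein metric.
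\end{abstract}

\section{Introduction}

Let $M$ be a compact $(n+1)$-manifold with no closed component, and let $x$ be a defining function for $\del M$. We call a metric $g$ on the interior of $M$ Poincar\'e-Einstein (PE) if $\Ric^g=-ng$ and $x^2g$ extends to a $C^2$ metric on $M$ with smooth restriction to $\del M$. The conformal class of this restriction is the conformal infinity $\frakc(g)$.

The deformation theory of these metrics was developed by Graham and Lee \cite{GL}, Biquard \cite{Bi}, Lee \cite{L} and Anderson \cite{A1}. Much less is known about which manifolds carry them. Mazzeo and Pacard \cite{MP} showed that boundary connected sums can be formed in the PE category, which amounts to attaching handles of index one. A complex hyperbolic analogue is in \cite{BR}, and the Yamabe constants of such sums are estimated in \cite{Y}. Craig \cite{Cr} obtained further examples by Dehn filling. Mazzeo and Pacard asked whether plumbing and surgery along submanifolds of the boundary are also possible, and gave reasons to doubt it.

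Our purpose is to show that all of these operations are possible. We use the weak nondegeneracy condition of \cite{MP}, localized to an open set $O\subset\del M$ (Definition~\ref{de:wnd}). For $O=\emptyset$ it is the usual nondegeneracy.

\begin{theorem}\label{th:1}
Let $n\geq4$, and let $g$ be a PE metric on $M^{n+1}$ which is weakly nondegenerate on $O$. Let $X$ be obtained from $M$ by attaching finitely many handles of any indices $0,1,\dots,n$, and let $Z\subset M$ be a compact set disjoint from these handles. Then $X$ carries a sequence of weakly nondegenerate PE metrics $g_j$ such that
\begin{itemize}
\item $g_j\to g$ smoothly on compact subsets of $Z-\del M$;
\item $\frakc(g_j)\to\frakc(g)$ smoothly on $Z\cap\del M$, and $\frakc(g_j)=\frakc(g)$ on $(Z\cap\del M)-O$.
\end{itemize}
\end{theorem}

With $O=\del M$, the hypothesis is the one used for index one in \cite{MP}. The preprint version of that paper quotes it as a property of all PE metrics, while the published version assumes it. It holds whenever $\pi_1(M,\del M)=0$ \cite{A1}.

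Hyperbolic space is nondegenerate, and a compact connected $(n+1)$-manifold with nonempty boundary can be built from a ball without handles of index $n+1$. Hence we obtain

\begin{corollary}\label{co:1}
Every compact connected manifold with nonempty boundary, of dimension at least five, carries a PE metric.
\end{corollary}

For example, $Y\times[0,1]$ is PE for every closed manifold $Y$ of dimension at least four, including spheres and tori. Such `wormholes' have been constructed in the physics literature with the help of matter fields \cite{MS}. Here they are vacuum solutions. Their conformal infinities necessarily have negative Yamabe type, by \cite{WY}, \cite{CG}.

The main difficulty is the top index $n$. A handle of lower index has a disc of dimension at least two as its cross-section, and can be modelled on a slowly varying family of warped products. The cross-section of an $n$-handle is an interval. Its natural model is the slab $dt^2+\cosh^2t\,g_N$, with $N$ a closed manifold which is nearly Einstein. Gluing in this slab introduces the topology of $N$, which must then be cancelled by lower handles. This is made possible by the next result, in which `$\e$-Einstein' includes curvature bounds that depend only on the dimension (\S2.3).

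\begin{theorem}\label{th:2}
For all $n\geq4$ and $\e,R>0$ there is a closed connected hypersurface $N\subset S^{n+1}$, with simply connected complementary components, which carries an $\e$-Einstein metric containing a ball isometric to a ball of radius $R$ in $\HH^n$.
\end{theorem}

Theorem~\ref{th:2} is proved by induction on $n$, by taking products. The key step is that a product of two hyperbolic spaces can be deformed on a compact set, keeping it almost Einstein, so as to contain a large ball of constant curvature.

\S2 collects background material and describes the models for the lower handles. The approximate solutions are built in \S3 and the linear theory is in \S4. In \S5 we deduce Theorem~\ref{th:1} from Theorem~\ref{th:2}, which is proved in \S6. In \S7 we return to the questions of \cite{MP} and say what is left open.

\section{Preliminaries}

\subsection{Geometry of PE metrics}

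By \cite{CDLS}, a PE metric can be written in a collar of the boundary as
\[
g=x^{-2}(dx^2+\gamma(x)),\qquad \gamma'(0)=0,
\]
where $\gamma$ is a smooth function of $x$ and $x^n\log x$. We always use the smooth structure defined by such a collar. Passing to it changes nothing on $\del M$ or outside an arbitrarily thin collar.

Write $\Delta=\mathrm{div}\,\mathrm{grad}$, $Bh=\delta h+\frac12d\,\mathrm{tr}\,h$ and $L=\nabla^*\nabla-2\Ro$, where $(\Ro h)_{ij}=R_{ipjq}h^{pq}$. At an Einstein metric the linearization of $2(\Ric^g+ng)$ is $L-2\delta^*B$, and
\begin{equation}\label{eq:comm}
L(\phi g)=\big((-\Delta+2n)\phi\big)g,\qquad L\delta^*\xi=\delta^*(\nabla^*\nabla+n)\xi .
\end{equation}
For a general metric these formulas acquire lower order terms whose coefficients are linear in $\Ric^g+ng$ and its first derivative.

Let $\Lambda^{j,\al}$ denote the H\"older spaces defined on balls of a fixed size. Where the injectivity radius is small, we first pull back by the exponential map. The constants in the Schauder estimates then depend only on bounds for the curvature and its derivatives.

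We use the following facts from \cite{Ma}, \cite{L}. On a PE manifold, $L:x\Lambda^{2,\al}\to x\Lambda^{0,\al}$ is Fredholm, and its range is the annihilator of the $L^2$ nullspace. An element $\kappa$ of this nullspace is trace-free and divergence-free. It has the form $x^{n-2}\kappa_0$ up to terms of norm $o(x^n)$, where $\kappa_0$ is a smooth trace-free tensor on $\del M$.

\begin{definition}\label{de:wnd}
The metric $g$ is weakly nondegenerate on an open set $O\subset\del M$ if $\kappa_0|_O=0$ implies $\kappa=0$. If $O$ is not mentioned, it is $\del M$.
\end{definition}

For a trace-free tensor $\eta$ on $\del M$ put $e(\eta)=\chi(x)x^{-2}\eta$, where $\chi$ is a cutoff equal to $1$ near $x=0$. Both $Le(\eta)$ and $Be(\eta)$ are $O(x)$. Define
\begin{equation}\label{eq:calL}
\calL(\eta,h)=L(e(\eta)+h)-2\delta^*Be(\eta).
\end{equation}

\begin{lemma}\label{le:M}
Let $g$ be weakly nondegenerate on $O$, and let $\Sigma\subset\del M$ be a closed submanifold of positive codimension. There is a finite dimensional space $\calS$ of smooth trace-free tensors supported in $O-\Sigma$ such that $\calL:\calS\oplus x\Lambda^{2,\al}\to x\Lambda^{0,\al}$ is surjective.
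\end{lemma}
\pf By Green's formula, $\int_M\langle\calL(\eta,0),\kappa\rangle$ is a fixed nonzero multiple of $\int_{\del M}\langle\eta,\kappa_0\rangle$. The nullspace is finite dimensional, and $\kappa$ is determined by $\kappa_0|_{O-\Sigma}$. \epf

\subsection{Barriers}

\begin{lemma}\label{le:bar}
Let $P=\nabla^*\nabla-A$ act on a bundle with metric connection over an open set $U$, where $A$ is a symmetric endomorphism bounded above by a function $\lambda$. Suppose that $v>0$ and $(-\Delta-\lambda)v\geq cv$ with $c>0$. If $f$ is locally H\"older and $|f|\leq v$, then $Pu=f$ has a solution on $U$ with $|u|\leq v/c$.
\end{lemma}
\pf Kato's inequality and the maximum principle for $|u|/v$ give this bound for the Dirichlet problem on any smooth compact subdomain. That problem is therefore uniquely solvable, and we pass to the limit along an exhaustion. \epf

All our barriers have bounded logarithmic derivative, so Schauder theory upgrades this to an estimate in $v\Lambda^{2,\al}$ at unit distance from $\del U$.

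\subsection{Almost Einstein metrics}

A metric $g$ in dimension $d$ is {\it $\e$-Einstein} if
\[
\sup|\nabla^j(\Ric^g+(d-1)g)|<\e,\qquad \sup|\nabla^j\mathrm{Rm}|<C_d,\qquad j\leq10 .
\]
The constant $C_d$ will be enlarged finitely many times, but depends only on $d$. Nothing is assumed about the injectivity radius.

We often replace the parameter in a compact smooth family of metrics by a slowly varying function. On each unit ball the result is then close to a member of the family. For example, $dr^2+e^{2r}\gamma_r$ is almost hyperbolic when $r$ is large and $\gamma_r$ varies slowly. Thus the metric on the cross-section of a long enough expanding end can be changed at will, a device used by Farrell and Jones \cite{FJ}.

\subsection{The model metrics}

Let $n=k+m$ with $k,m\geq1$, and let $g_\sigma$ be a $k$-dimensional metric of constant curvature $-\sigma$, where $0\leq\sigma\leq1$. Consider Einstein metrics
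\begin{equation}\label{eq:model}
dt^2+a^2g_\sigma+b^2g_{S^m},\qquad a(0)=b'(0)=1,\quad a'(0)=b(0)=0 .
\end{equation}
Near $t=0$ there is a unique smooth solution $(a_\sigma,b_\sigma)$, which depends smoothly on $\sigma$ \cite{EW}, \cite{Bo}. If $\sigma=1$ or $k=1$ it is $a=\cosh t$, $b=\sinh t$. The conformal infinities of these metrics are, up to scale, the model spaces for surgery used in \cite{ADH}.

We also allow $m=0$, with $\sigma=1$, $a=\cosh t$ and $t\in\RR$. Let $\lambda$ be the largest eigenvalue of $\Ro$.

\begin{lemma}\label{le:model}
For $m\geq1$ the solution exists for all $t>0$, and
\[
\tanh t\leq a'/a\leq1\leq b'/b\leq\coth t .
\]
For $n\geq4$ and $m\geq0$ there are constants $C,c>0$, independent of $\sigma$, such that $v=a^{-1}+Ca^{-(n-3/4)}$ satisfies $(-\Delta-2\lambda)v\geq cv$.
\end{lemma}
\pf Put $p=a'/a$, $q=b'/b$ and
\[
w=1-\sigma a^{-2}-p^2,\qquad W_1=a''/a-1,\qquad W_2=pq-1 .
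\]
Assume first that $m\geq1$, $k>1$ and $\sigma<1$. The Einstein equations say that
\[
W_1+mW_2=(k-1)w,\qquad b''/b=1-kW_1/m,
\]
\[
(m-1)(1+b^{-2}-q^2)=kW_2-kW_1/m .
\]
They give $(a^kb^m(q-p))'=a^kb^m((m-1)b^{-2}+(k-1)\sigma a^{-2})$, so $q>p$. Differentiating $w$ and $W_2$, and writing $D=W_2-W_1$, we find
\[
W_1'+npW_1=m(q-p)D,\qquad (a^{1-m}b^{m+1}D)'=\tfrac{n(m-1)}{m}\,a^{1-m}b^{m+1}pW_1 .
\]
At $t=0$ we have $W_1=W_2=(k-1)(1-\sigma)/(m+1)>0$. As long as $W_1>0$ we have $p>0$, hence $D\geq0$, and then $W_1$ cannot reach zero. So $0\leq W_1\leq W_2$ and $0\leq w\leq1$ throughout. The bounds on $p$ and $q$, and with them global existence, follow from $a''\geq a$, $b''\leq b$, $w\geq0$ and $pq\geq1$.

The curvature operator is diagonal, and the equations above show that its least eigenvalue is $K=-1-W_2$. If $h$ is trace-free with eigenvalues $h_i$, then
\[
\langle\Ro h,h\rangle=-K|h|^2+\sum_{i\neq j}(K_{ij}-K)h_ih_j\leq-(n+(n+1)K)|h|^2 .
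\]
Also $\Ro g=-ng$. For $m=1$ we have $D=0$, so $W_2=(n-2)w/2$. For $m\geq2$ we have $W_2\leq(k-1)w/m\leq(n-2)w/2$. Thus
\[
2\lambda\leq2+(n+1)(n-2)w .
\]
This also holds in the remaining cases, which are hyperbolic.

Next, $-\Delta a^{-\nu}=\nu(n-(k-1)\sigma a^{-2}-\nu p^2)a^{-\nu}$. For $\nu=n-\frac34\geq k-1$ the coefficient is at least $\nu(n-\nu+\nu w)$. When $n\geq4$ this exceeds $2+(n+1)(n-2)w$ at $w=0$ and at $w=1$, hence on all of $[0,1]$. For $\nu=1$ the coefficient tends to $n-1>2$ as $|t|\to\infty$, while $2\lambda\to2$, uniformly in $\sigma$. It remains to take $C$ large. \epf

\section{The approximate solution}

We attach one handle of index $k$, $1\leq k\leq n$, along a framed sphere $\Sigma\cong S^{k-1}$ in $\del M$. Put $m=n-k$. Identify a neighbourhood of $\Sigma$ in $\del M$ with a neighbourhood of $\Sigma\times\{0\}$ in $\Sigma\times\RR^{m+1}_y$, so that $\gamma(0)=\gamma_\Sigma+dy^2$ along $\Sigma$. Introduce coordinates by
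\[
x=e^{-s}/\cosh t,\qquad y=e^{-s}\tanh t\;\vartheta,\qquad\vartheta\in S^m .
\]
If $m=0$ we omit $\vartheta$ and let $t\in\RR$. Then $g$ differs by $O(e^{-s})$, with all derivatives, from
\[
g_0=\frac{dx^2+dy^2+\gamma_\Sigma}{x^2}=dt^2+\cosh^2t\,(ds^2+e^{2s}\gamma_\Sigma)+\sinh^2t\,g_{S^m}.
\]
Let $S$ be large. We keep $g$ outside $\{s>S\}$, and interpolate between $g$ and $g_0$ on $S\leq s\leq S+1$. The part $\{s>S+1\}$ is replaced by $F\times\RR^{m+1}$, where $F$ is a $k$-manifold with boundary $\Sigma$, as follows.

\medskip

{\it The case $k<n$.} Let $F$ be the disc $D^k$. Near its boundary we use $g_F=ds^2+e^{2\varphi(s)}\gamma_\Sigma$. Here $\varphi=s$ for $s\leq2S$, the slope $\varphi'$ decreases from $1$ to $0$ on $[2S,3S]$, and the higher derivatives of $\varphi$ are $O(1/S)$. At $s=3S$ we close up with $e^{2\varphi(3S)}$ times a fixed metric on $D^k$ which has a product collar over $\gamma_\Sigma$.

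Put $\sigma=(\varphi')^2$, extended by zero, and
\[
g_S=dt^2+a^2g_F+b^2g_{S^m}.
\]
For $t\leq T$ we take $a=a_\sigma(t)$ and $b=b_\sigma(t)$. For $t\geq T+1$ we freeze $a/\cosh t$ and $b/\sinh t$ at their values at $t=T$, and we interpolate in between. The number $T=T(S)$ tends to infinity sufficiently slowly.

\medskip

{\it The case $k=n$.} Take $N$ from Theorem~\ref{th:2}, with $\e=1/S$ and $R=5S$. Let $F$ be $N$ minus a ball about the centre of the hyperbolic ball, and identify $\del F$ with $\Sigma$. Let $s+\log2$ be the distance from the centre.

On $[S+1,2S]$ put $g_F=ds^2+e^{2s}\gamma_s$, where $\gamma_s$ moves from $\gamma_\Sigma$ to the round metric with derivatives $O(1/S)$. On $[2S,2S+1]$ interpolate to $g_N$, and use $g_N$ on the rest of $F$. Set
\[
g_S=dt^2+\cosh^2t\,g_F,\qquad t\in\RR .
\]

In both cases $g_S$ is conformally compact on
\[
X_1=M\cup(F\times D^{m+1}).
\]
Fix a large number $s_0$, independent of $S$. Let $\rho$ be a defining function for $\del X_1$ which equals $1/\cosh t$ for $s\geq s_0$ and on the added piece, and is independent of $S$ elsewhere.

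\begin{proposition}\label{pr:err}
The curvature of $g_S$ and its derivatives of order at most ten are bounded independently of $S$, and $\Ric^{g_S}+ng_S\to0$ in $\rho\Lambda^{0,\al}$ as $S\to\infty$.
\end{proposition}
\pf For a metric $x^{-2}\bar g$ with $|dx|_{\bar g}=1$, the tensor $\Ric+ng$ equals
\[
\Ric^{\bar g}+x^{-1}\big((n-1)\nabla^2x+(\Delta x)\bar g\big).
\]
On $S\leq s\leq S+1$, after a dilation by $e^S$, our metric has this form with $\bar g$ Euclidean up to $O(e^{-S})$ in $C^3$. So the error there is $O(e^{-S}\rho)$.

If $k=n$, the error on the added piece is $\Ric^{g_F}+(n-1)g_F$, whose norm is $O(\rho^2/S)$.

If $k<n$, then on $t\leq T$ the metric is locally within $C(T)/S$ of a model (\ref{eq:model}). On $t\geq T$, Lemma~\ref{le:model} shows that it differs by $O(e^{-2t})$ from $dt^2+e^{2t}\gamma$, where $\gamma$ has bounded geometry. The error there is $O(e^{-2t})=O(e^{-T}\rho)$. The same descriptions give the curvature bounds. \epf

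\begin{remark}\label{re:almost}
\rm For $k<n$ this construction does not use Theorem~\ref{th:2}, and it makes sense for any $n\geq2$. If it is applied to an $\e$-Einstein metric with an end $dr^2+e^{2r}\gamma$, it gives an $\e$-Einstein metric on the new manifold when $S$ is large. A further cutoff makes the new end of the same form.
\end{remark}

\section{Linear estimates}

The slab over $N$ need not be stable, and we cannot invert $L$ on it with fixed conformal infinity. Instead we use the freedom to vary the conformal infinity.

On $\RR\times N$ let $g=dt^2+\cosh^2t\,g_N$ and $\rho=1/\cosh t$. For a pair $\eta=(\eta_+,\eta_-)$ of trace-free tensors on $N$, let $e(\eta)$ be $\cosh^2t\,\eta_\pm$ for $\pm t\geq2$, cut off to zero for $|t|\leq1$. Define $\calL$ by (\ref{eq:calL}), and write
\[
\|(\eta,h)\|=\|\eta\|_{C^3}+\|h\|_{\rho\Lambda^{2,\al}},\qquad\|f\|=\|f\|_{\rho\Lambda^{0,\al}} .
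\]

\begin{lemma}\label{le:slab}
Let $N^n$ be closed and $\e$-Einstein, with $\e\leq1$. For every $f$ there is a pair $(\eta,h)$ with
\[
\|(\eta,h)\|\leq C\|f\|,\qquad\|\calL(\eta,h)-f\|\leq C\e\|f\|,
\]
where $C$ is independent of $N$ and $\e$. Moreover $\|\eta\|_{C^j}\leq C(j,N)\|f\|$ for all $j$.
\end{lemma}
\pf We have $-\Delta\rho\geq\rho$ and $-\Delta\rho^2\geq2\rho^2$. The $1$-form $V=\cosh t\,dt$ satisfies $\nabla V=\sinh t\,g$. Let $\odot$ denote the symmetric product.

{\it Step 1: tangential trace-free tensors.} Write such a tensor as $\cosh^2t\,u$, where $u(t)$ is a trace-free tensor on $N$. The tangential trace-free part of $L$ acts on $u$ by
\[
\calP=-\del_t^2-n\tanh t\,\del_t+\rho^2Q,
\]
where $Q$ is the trace-free part of $\nabla_N^*\nabla_N-2\Ro_N$. The remaining components of $L(\cosh^2t\,u)$ are a multiple of $\rho\tanh t\,\delta_Nu$ and a tangential trace term $O(\rho^2u)$. We shall solve $\calP u=f_0$, where $f_0$ is the tangential trace-free part of $f$. Normalize $\|f_0\|=1$.

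If the curvature term in $Q$ is dropped, Lemma~\ref{le:bar} with barrier $\rho$ gives a solution $u_0\in\rho\Lambda^{2,\al}$. The remainder $f_1=f_0-\calP u_0$ is bounded in $\rho^3\Lambda^{2,\al}$. In particular $|Qf_1|\leq C\rho$.

The maximum principle and interior parabolic estimates show that the heat semigroup of $Q$ on $C^0(N)$ satisfies
\[
\|e^{-\tau Q}\|\leq C,\qquad\|Qe^{-\tau Q}\|\leq C/\tau,\qquad0<\tau\leq1 .
\]
Put $f_2=e^{-\delta Q}f_1$. Then $|f_1-f_2|\leq C\delta\rho$, while $f_1$ and $f_2$ are bounded in $\rho\Lambda^{1}$ independently of $\delta$. By interpolation we can fix $\delta$, independently of $N$, so that $\|f_1-f_2\|\leq\frac12$. Writing $Q^je^{-\delta Q}=(Qe^{-\delta Q/j})^j$, we get
\begin{equation}\label{eq:Qj}
|Q^jf_2|\leq C^{j+1}j!\,\rho^3 .
\end{equation}

Now we solve $\calP u=f_2$ as a {\it Cauchy} problem, with $u(0)=u'(0)=0$. Define
\[
Kh(t)=\int_0^t\rho(\tau)^n\int_0^\tau\rho(\tau')^{2-n}h(\tau')\,d\tau'\,d\tau,\qquad u=-\sum_{j\geq0}K^{j+1}Q^j(\rho^{-2}f_2).
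\]
For $|\tau'|\leq|\tau|$ we have $\rho(\tau)^n\rho(\tau')^{2-n}\leq\rho(\tau)\rho(\tau')$. Hence $K$ is dominated by double integration in the variable $\int\rho\,dt\in(-\pi/2,\pi/2)$, and $\|K^j\|\leq(\pi/2)^{2j}/(2j)!$ in the supremum norm.

By (\ref{eq:Qj}), the series converges after applying any power of $Q$, and $|Q^iu|\leq C_i$. The equation $(\rho^{-n}u')'=\rho^{-n}(\rho^2Qu-f_2)$ then gives $|Q^iu'|+|Q^iu''|\leq C_i\rho^2$. So $u$ has smooth limits $\eta_\pm$ as $t\to\pm\infty$, and $\cosh^2t\,u=e(\eta)+h$ with $\|(\eta,h)\|\leq C$.

We have solved $\calP u=f_0$ up to an error of norm at most $\frac12$. Iterating gives an exact solution with the same bounds.

{\it Step 2: the other components.} What is left of $f$ has the form $V\odot\zeta+\phi g+\delta^*\xi$. Here $\zeta\in\rho^2\Lambda^{0,\al}$, $\phi\in\rho\Lambda^{0,\al}$ and $\xi\in\rho\Lambda^{1,\al}$ have norms at most $C\|f\|$.

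The curvature tensor of $g$ agrees with the hyperbolic one whenever one argument is $V$. Therefore
\[
L(V\odot\omega)=V\odot(\nabla^*\nabla-1)\omega-2\delta^*(\sinh t\,\omega)+2\langle V,\omega\rangle g .
\]
Solve $(\nabla^*\nabla-1)\omega=\zeta$ using the barrier $\rho^2$. This removes $V\odot\zeta$ and changes $\phi$ and $\xi$ by terms obeying the same bounds. Finally, invert $-\Delta+2n$ and $\nabla^*\nabla+n$ using the barrier $\rho$. By (\ref{eq:comm}) this removes $\phi g+\delta^*\xi$, up to an error of norm $O(\e)\|f\|$. \epf

We return to $(X_1,g_S)$. Take $\calS$ from Lemma~\ref{le:M}, and take $s_0$ so large that $e(\eta)$ vanishes on $\{s\geq s_0\}$ for $\eta\in\calS$. The {\it admissible} boundary variations $\eta$ are the elements of $\calS$, to which, if $k=n$, we may add trace-free tensors on the two copies of $F$ supported beyond $s=2S+1$. The norms and $\calL$ are defined as above.

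\begin{proposition}\label{pr:lin}
For $S$ large, every $f\in\rho\Lambda^{0,\al}(X_1)$ equals $\calL(\eta,h)$ for some $h$ and some admissible $\eta$, with $\|(\eta,h)\|\leq C\|f\|$ and $C$ independent of $S$. Moreover $\|\eta\|_{C^j}\leq C(j,S)\|f\|$ for all $j$.
\end{proposition}
\pf By iteration, it suffices to solve the equation up to an error $o(1)\|f\|$. We treat the regions one after another. Note that a cutoff function of $s$ with derivatives $O(1/S)$ has gradient and Hessian of size $O(\rho/S)$. So its commutator with $\calL$ has norm $O(1/S)$.

If $k=n$, first apply Lemma~\ref{le:slab} to the part of $f$ lying beyond $s=3S$, and cut off the solution slowly on $[2S+1,3S]$. Up to an error $O(1/S)\|f\|$, this leaves a right hand side supported in the complement of the region beyond $s=3S+1$.

Next let $U$ be the union of $\{s>s_0\}$ and the added piece if $k<n$, and let $U=\{s_0<s<4S+1\}$ if $k=n$. On $U$ the metric is locally close to the models of \S2.4, provided $s_0$ and $S$ are large. Hence the function $v$ of Lemma~\ref{le:model}, formed with the warping function $a$ used in \S3, is a barrier for $L$ on $U$. It is comparable to $\rho$. Solve on $U$ by Lemma~\ref{le:bar}. Cut off the solution on $[s_0+1,s_0+2]$, and if $k=n$ also slowly on $[3S+1,4S]$.

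Up to $O(1/S)\|f\|$, the new right hand side is supported in $M-\{s>s_0+2\}$, and its norm in $x\Lambda^{0,\al}(M)$ is at most $C\|f\|$. Solve for it on $M$ by Lemma~\ref{le:M}. On $\{s\geq s_0\}$ the solution is $O(x)\|f\|=O(e^{-s}\rho)\|f\|$. Cutting it off on $[S-1,S]$ costs only $O(e^{-S})\|f\|$. \epf

\section{Proof of Theorem 1}

For admissible $\eta$ put $g_\eta=g_S+e(\eta)$ and $g'=g_\eta+h$, and define
\[
\Phi(\eta,h)=\Ric^{g'}+ng'+(\delta^{g'})^*B^{g_\eta}h .
\]
Near the boundary, $e(\eta)$ changes only the metric on the level sets of $x$ or $t$, so $\Ric^{g_\eta}+ng_\eta=O(\rho)$. Thus $\Phi$ maps a ball of fixed radius smoothly into $\rho\Lambda^{0,\al}$, with second derivative bounded independently of $S$.

By Proposition~\ref{pr:err}, $\Phi(0)\to0$ and $2D\Phi(0)-\calL\to0$ as $S\to\infty$. Successive approximation with Proposition~\ref{pr:lin} now gives a zero $(\eta,h)$ of $\Phi$ with norm at most $C\|\Phi(0)\|$. The corrections decrease geometrically, so $\eta$ is smooth. Since $\Ric^{g'}<0$ and $B^{g_\eta}h$ vanishes at infinity, the Bianchi identity and the maximum principle force $B^{g_\eta}h=0$ \cite{Bi}. Hence $g'$ is Einstein.

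To check regularity, recall that $L$ has no indicial roots in $(0,n)$. As in \cite{GL}, there is therefore a smooth two-term expansion $h_1=O(\rho)$ with $\Phi(\eta,h_1)=O(\rho^3)$. Then $L_{g_\eta}(h-h_1)$ is $O(\rho^3)$ plus $O(\rho)$ times derivatives of $h-h_1$ of order at most two. If $u$ decays at a rate in $(0,n)$ and $Lu$ decays at a faster rate in $(0,n)$, then $u$ decays at the faster rate \cite{L}. Applying this twice gives $h-h_1\in\rho^3\Lambda^{2,\al}$. So $\rho^2g'$ is $C^2$ up to the boundary, and $g'$ is PE.

As $S\to\infty$, $g'$ converges to $g$ in the sense stated in the theorem. Its conformal infinity on $Z\cap\del M$ is changed only by a small element of $\calS$.

We claim that $g'$ is weakly nondegenerate on the open set $O'=(O\cap\del X_1)\cup(\del X_1-Z)$. The map $D\Phi(\eta,h)$ is surjective, being close to $\frac12\calL$. Each element of its range is the linearized Einstein operator applied to some $e(\dot\eta)+\dot h$, plus a term $\delta^*\xi$ with $\xi=O(\rho)$. Suppose that $\kappa$ lies in the $L^2$ nullspace of $L_{g'}$ and that $\kappa_0=0$ on $O'$. Since $\dot\eta$ is supported in $O'$, integration by parts produces no boundary terms. So $\kappa$ is orthogonal to the whole range, and $\kappa=0$.

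The construction can therefore be repeated. A handle of index $0$ is just a disjoint copy of hyperbolic space. This proves the theorem when all indices are less than $n$.

For $k=n$ we have obtained a metric on $X_1=M\cup(F\times[-1,1])$, and we must still recover the handle. Remove from $S^{n+1}$ a small ball which meets $N$ in an equatorial disc. What remains is a ball containing $F$. Identify it with the handle $D^n\times[-1,1]$ so that a tubular neighbourhood $F\times[-1,1]$ meets its boundary in the attaching region $\del D^n\times[-1,1]$. We use this identification of $\del F$ with $\Sigma$ in \S3.

The rest of the handle consists of two simply connected cobordisms $A_\pm$, relative to the boundary, from $F$ to $D^n\times\{\pm1\}$. A $1$-connected cobordism of dimension at least five has a handle decomposition without $0$- and $1$-handles \cite{W2}. Apply this to $A_\pm$ starting from $D^n$, and turn the decomposition upside down. Then $A_\pm$ is built on $F$ from handles of index at most $n-1$, which we already know how to attach. This completes the proof. \epf

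\section{Almost Einstein hypersurfaces}

We now prove Theorem~\ref{th:2}. Throughout this section the dimension is $n$.

\subsection{Hyperbolic balls inside products}

\begin{proposition}\label{pr:pocket}
Let $\Pi$ be a product of two real hyperbolic spaces of dimensions at least two, with $\dim\Pi=n\geq6$, scaled so that $\Ric=-(n-1)g$. For all $\e,R>0$ there is an $\e$-Einstein metric on $\Pi$ which equals the product metric outside a compact set and contains a ball of radius $R$ in $\HH^n$.
\end{proposition}

The ansatz below is of the kind known in holography as a Q-lattice \cite{DG}. The role of the matter fields is played here by the logarithmic scales of flat directions.

\medskip

\pf {\it Step 1: an ordinary differential equation.} Put $l=n-2$ and $c=n-1$, and let $\mathbf 1=(1,\dots,1)\in\RR^l$. In horospherical coordinates on the two factors, $\Pi$ is
\[
c^{-1}(l\,du^2+ds^2)+\sum_{i=1}^le^{2(u+s\theta_i)}dw_i^2
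\]
for a unit vector $\theta\perp\mathbf 1$. Since $l\geq4$, there are orthonormal vectors $\xi,\xi'$ perpendicular to $\mathbf 1$ and $\theta$.

A {\it profile} consists of a number $\omega>0$ and functions $\nu,A,f$ of $u$, with $\nu,A>0$. It defines the metric
\begin{equation}\label{eq:G}
G=\nu^2du^2+A^2ds^2+\sum e^{2\al_i}dw_i^2,\qquad\al=u\mathbf 1+s\theta+f\,(\xi\cos\omega s+\xi'\sin\omega s).
\end{equation}
Let a prime denote $d/dt$, where $dt=\nu\,du$, and set
\[
a=\frac{A'}A,\quad b=u',\quad z=\frac1A,\quad x=\frac{\omega f}A,\quad y=f',
\]
\[
\kappa=\omega z,\qquad H=a+lb,\qquad\mu^2=x^2+z^2 .
\]
On the $(u,s)$-plane, the Ricci tensor of $G$ is that of the plane minus $\sum(\nabla^2\al_i+d\al_i^2)$. In the direction $w_i$ its eigenvalue is $-\Delta\al_i-l\langle\nabla\al_i,\nabla u\rangle$, computed on the plane. Since $\sum d\al_i^2$ does not depend on $s$, the equation $\Ric=-cG$ reduces to
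\begin{equation}\label{eq:ode}
\begin{gathered}
a'=c-\mu^2-Ha,\qquad b'=c-Hb,\qquad z'=-az,\\
x'=\kappa y-ax,\qquad y'=\kappa x-Hy,
\end{gathered}
\end{equation}
together with the constraint $H^2-a^2-lb^2-y^2+\mu^2=lc$. The flow preserves the constraint. Note that
\begin{equation}\label{eq:H}
H'=c^2-H^2-\mu^2,\qquad\mu\mu'=-a\mu^2+\kappa xy,\qquad\kappa'=-a\kappa .
\end{equation}

{\it Step 2: shooting.} The metric $\Pi$ is the equilibrium $a=x=y=0$, $z^2=lb^2=c$. On the constraint surface its eigenvalues solve $\Lambda^2+H\Lambda=2c$ and $\Lambda^2+H\Lambda=c\omega^2$. So it is hyperbolic, and its unstable manifold is locally a graph over the $(a,x)$-plane.

Fix an interval $[\omega_0,\omega_1]$. Consider the orbits in the unstable manifold through the small half circle $(a,x)=\delta(\cos\beta,\sin\beta)$, $0\leq\beta\leq\pi$, and put $u=0$ on this half circle. All these orbits satisfy
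\[
H\leq c,\qquad b\geq1,\qquad 0\leq y\leq x .
\]
Indeed these inequalities hold near the equilibrium, and they are preserved by (\ref{eq:ode}) and (\ref{eq:H}). While $a\geq0$ we also have $l\leq H$ and $a\leq1$, so the orbit continues to exist.

The two disjoint open sets
\[
\mathcal A=\{a>\tfrac14,\ \mu^2<\tfrac c2,\ \kappa<\tfrac18\},\qquad\mathcal B=\{a<0,\ \mu^2>c\}
\]
are forward invariant. Put $W=Ae^{lu}$. Then $(Wa)'=W(c-\mu^2)$ and $Wa\to0$ as $t\to-\infty$. So any orbit on which $a$ becomes negative enters $\mathcal B$. In particular the orbit $\beta=\pi$ does.

Suppose that on some solution $\kappa xy\equiv0$, $a\geq0$, and $\mu^2<c$ at some time. Then $\mu$ decreases, and $a'\geq c-\mu^2-ca$ shows successively that
\begin{equation}\label{eq:escape}
\liminf a>0,\qquad\mu\to0,\qquad\liminf a\geq1 .
\end{equation}
This applies to the orbit $\beta=0$, which therefore enters $\mathcal A$.

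Call an orbit {\it critical} if it enters neither set. The critical parameters separate the two sides $\beta=0$ and $\beta=\pi$ of the rectangle of parameters $(\omega,\beta)$. Hence they contain a compact connected set $\mathcal C$ which meets both $\omega=\omega_0$ and $\omega=\omega_1$.

{\it Step 3: critical orbits.} On a critical orbit $0\leq a\leq1$ and $l\leq H\leq c$. The first equation of (\ref{eq:H}) bounds the integral of $\mu^2$ over unit intervals, and $\mu'\geq-\mu$. So $\mu\leq C$. Next, $(x+y)'\geq(\kappa-c)(x+y)$ and $\kappa'\geq-\kappa$, so
\begin{equation}\label{eq:xy}
x+y\leq Ce^{-\kappa/e}.
\end{equation}
These constants do not depend on $\omega$. The curvature of $G$ and its derivatives are polynomials in $a,b,x,y,z,\kappa$ with bounded coefficients, and $\kappa$ occurs only in monomials containing $x$ or $y$. So they too are bounded independently of $\omega$. We need three further facts.

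(i) {\it $\kappa$ decreases to zero.} Otherwise $f=x/\kappa$ would be bounded. But $f$ is positive and increasing, and $y'\geq\kappa^2f-cy$ would then keep $f'=y$ bounded away from zero.

(ii) {\it If $\kappa$ is small at some time, then so are $a$, $y$, $\mu^2-c$ and $lb^2-c$, uniformly in $\omega$.} To see this, take a limit of time translates of critical orbits along which $\kappa\to0$. It is a bounded solution on $\RR$ with $\kappa=0$, and so $y=0$. It does not enter $\mathcal A$, so $\mu^2\geq c$ everywhere by (\ref{eq:escape}). Since $\mu'=-a\mu$ and $\mu$ is bounded, $a$ is integrable. Hence $a$ and $a'$ tend to zero at both ends, and $\mu^2\to c$ at both ends. Being monotone, $\mu$ is constant. Thus $a=0$, and the constraint gives $lb^2=c$.

(iii) {\it If $\omega$ is large, $G$ contains an arbitrarily large, almost hyperbolic ball.} Centre the orbit at a time when $\kappa=\sqrt\omega$, and let $\omega\to\infty$. On bounded intervals $z\to0$, and $\kappa^j(x+y)\to0$ for all $j$ by (\ref{eq:xy}). Any limit satisfies $H'=c^2-H^2$ and $H\geq l$ on all of $\RR$. So $H=c$, and boundedness gives $a=b=1$. The pointed limit of $G$ is thus $\HH^n$.

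{\it Step 4: a path of profiles.} Write
\[
\nu=e^{\lambda_1}\sqrt{l/c},\qquad A=e^{\lambda_2}\sqrt{(1+\omega^2f^2)/c} .
\]
Call a profile {\it slow} at $u$ if $\kappa$ is small there, and $\lambda_1$, $\lambda_2$, $df/du$ are small together with their first fifteen derivatives. By (\ref{eq:ode}), a sufficiently slow profile is $\e$-Einstein. By (ii) and (\ref{eq:ode}), a critical orbit is as slow as we like wherever $\kappa$ is small enough.

Choose $\omega_1$ as in (iii). Choose $\omega_0$ so small that critical orbits with $\omega=\omega_0$ are slow everywhere; this is possible because $\kappa\leq\omega\sqrt c$.

By (i) and compactness there is a number $U$ such that all orbits in $\mathcal C$ are slow for $u\geq U$, and very close to the equilibrium for $u\leq-U$. Cut off $\lambda_1,\lambda_2,f$ on $[-U-1,-U]$, and cut off $\lambda_1,\lambda_2,df/du$ on $[U,U+1]$. We obtain a connected family of $\e$-Einstein profiles. Each equals $\Pi$ for $u\leq-U-1$, and is constant and slow for $u\geq U+1$.

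A member with $\omega=\omega_0$ is joined to $\Pi$ through slow profiles by scaling $\lambda_1,\lambda_2,f$ to zero. The $\e$-Einstein and slowness conditions are open among profiles with this behaviour for $|u|\geq U+1$. Therefore there is a smooth path $G_\tau$, $0\leq\tau\leq1$, of such profiles. We may assume that $G_\tau=\Pi$ for $\tau$ near $0$, and that $G_1$ contains the ball from (iii).

{\it Step 5: localization.} Let $\chi:\RR\to[0,1]$ have compact support and equal $1$ near $0$. For $\tau_0\in[0,1]$, replace $\tau$ by $\tau_0\chi(\delta s)$, and replace the phase $\omega s$ in (\ref{eq:G}) by $\psi(s)=\int_0^s\omega$. For $\delta$ small the resulting metric is $\e$-Einstein. It equals $\Pi$ for $u\leq-U-1$, and also for $s$ outside a compact interval $I$.

For $u\geq U+1$ the quantities $f$ and $\omega$ depend only on $s$, and the metric is the member $v=0$ of the family
\[
c^{-1}\Big(l\,du^2+\big(\sigma_v'(s)^2+(1-v)^2\omega^2f^2\big)ds^2\Big)+\sum e^{2\al_i}dw_i^2,
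\]
\[
\al=u\mathbf 1+\sigma_v(s)\theta+(1-v)f\,(\xi\cos\psi+\xi'\sin\psi),\qquad0\leq v\leq1 .
\]
Here $\sigma_v$ are diffeomorphisms of $\RR$ with a common compact support, such that $\sigma_0=\mathrm{id}$ and $\sigma_v'=1+Ev$ on $I$. The constant $E$ is an upper bound for $\omega|f|$.

Off $I$ these metrics are $\Pi$ in other coordinates. On $I$ they are locally close to constant profiles whose value of $\kappa$ is at most $\sqrt2$ times the original one, because
\[
(1+Ev)^2+(1-v)^2\omega^2f^2\geq\tfrac12(1+\omega^2f^2).
\]
So they are $\e$-Einstein, if our profiles were taken slow enough. At $v=1$ the term containing $f$ has disappeared. We prolong the family by moving $\sigma_1$ back to the identity. Each member is invariant under translation in $u$ combined with dilation of $w$. So we may let the family parameter increase slowly with $u$.

We now have a smooth path of $\e$-Einstein metrics, indexed by $\tau_0$, which are independent of $w$ and equal to $\Pi$ outside a fixed compact subset of the $(u,s)$-plane. For $\tau_0=0$ only the diffeomorphisms $\sigma$ remain. Interpolating them linearly to the identity prolongs the path to $\Pi$ itself.

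Finally, let the parameter of this path be a compactly supported, slowly varying function of $w$, with $\tau_0=1$ on a large ball. The metric now equals $\Pi$ outside a compact set, and it still contains a large almost hyperbolic ball. One more cutoff makes a ball of radius $R$ exactly hyperbolic. \epf

\subsection{Dimensions four and five}

To start the induction we perform surgery on hyperbolic manifolds.

\begin{lemma}\label{le:geod}
For $n\geq4$ and $D>0$ there is a closed spin hyperbolic $n$-manifold $Y$, with injectivity radius at least $D$, such that $H_1(Y;\ZZ)$ is generated by closed geodesics whose $D$-neighbourhoods are disjoint embedded tubes.
\end{lemma}
\pf Start with a closed arithmetic hyperbolic manifold of simplest type. It has finite covers which are spin \cite{Su}, have $b_1\geq3$ \cite{Mi}, and have injectivity radius greater than a number $D'\gg D$. Its fundamental group is virtually RFRS \cite{BHW}, \cite{Ag}, and has vanishing first $L^2$ Betti number. By Kielak's theorem \cite{Ki}, such a group has a finite index subgroup which maps onto $\ZZ$ with finitely generated kernel. So there is a cover $Y_0$ with the properties above and a surjection $\phi:\pi_1Y_0\to\ZZ$ with finitely generated kernel.

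Call a closed geodesic {\it taut} if it is isometrically embedded. A geodesic segment of length less than $D'$ with both ends on a taut loop lies in that loop. A closed geodesic which is not taut is homologous to a sum of two shorter loops.

Let $\tau$ be a shortest loop with $\phi(\tau)\neq0$. It is taut, and after passing to a cyclic cover we may assume $\phi(\tau)=1$. Choose a surjection $\psi:\pi_1Y_0\to\ZZ^2$ with $\psi(\tau)=0$. Let $\tilde Y$ be the cover with group $\ZZ\times(\ZZ/p)^2$ defined by $(\phi,\psi)$, and let $T$ generate the factor $\ZZ$. The preimage of $\tau$ consists of $p^2$ lines. These are $T$-invariant and at least $D'$ apart.

The group $\pi_1\tilde Y$ is the kernel of $\ker\phi\to(\ZZ/p)^2$. By Schreier's lemma it is generated by finitely many words of length $O(p)$. Splitting loops repeatedly, we see that $H_1(\tilde Y)$ is generated by a finite set $\Gamma$ of taut loops of length $O(p)$. Such a loop comes within $D'/4$ of only $O(p)$ of the lines. So for $p$ large, each $\gamma\in\Gamma$ stays at distance at least $D'/4$ from some line $\tau_\gamma$.

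Fix a very large integer $P$. Every translate of $\Gamma$ generates the Noetherian group $H_1(\tilde Y)$. Choosing one loop at a time outside the span of the previous ones, we find $\gamma_1,\dots,\gamma_r\in\Gamma$ such that the loops $T^{iP}\gamma_i$ generate it. Put $Y=\tilde Y/T^{rP}$.

Define a loop $\beta$ which winds once around $Y$, as follows. Near $T^{iP}\gamma_i$ it follows the line $\tau_{\gamma_i}$. About halfway to the next loop it crosses, if necessary, to the next line along a shortest segment between the two lines. Then $\beta$ and the loops $T^{iP}\gamma_i$ generate $H_1(Y)$.

Distinct lifts of these loops to $\HH^n$ are at least $D'/4$ apart. This is clear from tautness and the choice of $\tau_\gamma$ and $P$, except near a crossing segment. There it holds because the distance from a point of the segment to either line is realized along the segment.

Finally, $\beta$ has right angles and sides of length at least $D'$. So its lifts lie within a universal distance of geodesics, and we may replace $\beta$ by a closed geodesic. \epf

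\begin{proposition}\label{pr:45}
For $n=4,5$ and all $\e,R>0$ there is a closed spin $\e$-Einstein $n$-manifold with $H_1=0$ which contains a ball of radius $R$ in $\HH^n$. For $n=4$ it has signature zero.
\end{proposition}
\pf We first construct a spin cobordism $W$ from $T^{n-1}$ to $S^1\times S^{n-2}$, with handles of index at most $n-2$ and with $\pi_1W=\ZZ$. The first circle of the torus and the factor $S^1$ will both generate $\pi_1W$, and the other circles of the torus will be null-homotopic.

Recall that $T^3$ is obtained by $0$-surgery on the Borromean rings. For $n=5$, let $W$ be the product of $S^1$ with the trace of these three surgeries. For $n=4$, let $W$ be the trace of the last two, which runs between $S^1\times S^2$ and $T^3$.

Start with the cusp $dr^2+e^{2r}g_{T^{n-1}}$, $r\geq0$, over a product torus. Attach the handles of $W$ at $r=\infty$ by Remark~\ref{re:almost}. By \S2.3 we may deform the new end so that it agrees, near some radius $R_1$, with the hyperbolic tube
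\[
dr^2+\cosh^2r\,dy^2+\sinh^2r\,g_{S^{n-2}},\qquad y\in\RR/\ZZ .
\]
Truncate at this radius and pass to the $j$-fold cyclic cover $W_j$.

For $j$ large the first circle of the torus is long. We close off that boundary component by $D^2\times T^{n-2}$, using the model (\ref{eq:model}) with $m=1$ and $\sigma=0$, as in \cite{A2}, \cite{Ba}. This is possible with small error because $a'/a$ and $b'/b$ tend to $1$. The result is a simply connected $\e$-Einstein manifold $F_j$. Near its boundary $S^1\times S^{n-2}$ it is a hyperbolic tube of length $j$ and radius $R_1$, and $R_1$ does not depend on $j$.

The manifold $F_j$ is spin, since one of the two spin structures on $W_j$ extends over $D^2\times T^{n-2}$. For $n=4$ its signature is zero. Indeed, each of the last two rings is a $0$-framed unknot in a ball of $S^1\times S^2$. Hence the intersection form of $W_j$ vanishes on the span of the lifts of either handle, and these two subspaces span $H_2(W_j)$ modulo the boundary.

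Now take $Y$ from Lemma~\ref{le:geod} with $D$ very large. Replace the $R_1$-tube about each of the geodesics by $F_j$, where $j$ is the integer part of its length. The discrepancy in length and the normal holonomy can be spread along the tube, so they cause an error which tends to zero as $D\to\infty$. The holonomy can be undone in two homotopically distinct ways, and we choose the one for which the spin structures match.

The new manifold is spin and has $H_1=0$. For $n=4$ it has the signature of $Y$, which is zero. A large hyperbolic ball survives at distance $D/2$ from any one of the geodesics. \epf

\subsection{Proof of Theorem 2}

The following lemma collects standard facts from surgery theory. Case (a) is essentially due to Cochran \cite{Co}.

\begin{lemma}\label{le:emb}
Let $N^n$ be a closed connected spin manifold with $H_1(N)=0$. Suppose that one of the following holds:
\begin{enumerate}
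\item[(a)] $n=4$ and the signature of $N$ is zero;
\item[(b)] $n=5$, or $n=6$ and $H_2(N)=0$;
\item[(c)] $n\geq4$ and $N$ embeds in an integral homology $(n+1)$-sphere.
\end{enumerate}
Then $N$ embeds in $S^{n+1}$ with simply connected complementary components.
\end{lemma}
\pf A compact spin manifold of dimension at least five with $H_1=0$ is homology cobordant, relative to its boundary, to a simply connected one. This is Kervaire's construction \cite{Ke}: kill $\pi_1$ by $2$-handles with spin framings, and kill the new classes in $H_2$ by $3$-handles.

In case (c), both complementary components are spin and have $H_1=0$. Applying this construction to each of them, we obtain a homotopy sphere. A connected sum with its inverse, performed away from $N$, makes it standard.

In case (b), $N$ is homology cobordant to a simply connected spin manifold $N^+$. We use Smale's classification \cite{Sm}. If $n=6$, then $N^+$ is a connected sum of copies of $S^3\times S^3$. If $n=5$, it is determined by $H_2$, and is a connected sum of copies of $S^2\times S^3$ and of boundaries of regular neighbourhoods of Moore spaces $S^2\cup_je^3$ in $S^6$. In either case $N^+$ embeds in $S^{n+1}$. Cutting along $N^+$ and inserting the doubled cobordism puts us in case (c).

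In case (a), $H_2(N)=\Lambda_+\oplus\Lambda_-$ is a sum of two Lagrangians. By Wall's theorems \cite{W1}, spin surgeries on circles turn $N$ into a connected sum $N_1$ of copies of $S^2\times S^2$, and every Lagrangian summand of $H_2(N_1)$ is the kernel of a filling by $\natural(S^2\times D^3)$.

Since $H_1(N)=0$, we have $H_2(N_1)=H_2(N)\oplus(\Lambda_0\oplus\Lambda_0^*)$. Here $\Lambda_0$ is spanned by the belt spheres and $\Lambda_0^*$ is a dual isotropic summand. Let $A_\pm$ be the trace of the surgeries, filled along $\Lambda_\pm\oplus\Lambda_0^*$. Then $A_\pm$ is simply connected and $H_2(A_\pm)=H_2(N)/\Lambda_\pm$. So $A_+\cup_NA_-$ is a homotopy sphere, and (c) applies. \epf

For $n=4,5$, Theorem~\ref{th:2} follows from Proposition~\ref{pr:45} and Lemma~\ref{le:emb}.

For $n\geq6$ we use the existence of hyperbolic integral homology $3$-spheres $Y$ which contain arbitrarily large embedded balls \cite{PS}, \cite{BD}. Let $N'=Y$ if $n=6$. If $n\geq7$, let $N'$ be given by the theorem in dimension $n-3$. Put $N=Y\times N'$, and scale the factors to have Ricci curvature close to $-(n-1)$.

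The manifold $N$ is spin and almost Einstein, and $H_1(N)=0$. It contains an arbitrarily large ball of $\Pi$. Proposition~\ref{pr:pocket} then provides the required metric on $N$.

If $n=6$, then $H_2(N)=0$ and case (b) of the lemma applies. If $n\geq7$, embed $Y$ in $\RR^{n+1}$. Its normal bundle is stably trivial and has rank greater than three, so it is trivial. Hence $N\subset Y\times\RR^{n-2}\subset S^{n+1}$, and case (c) applies. \epf

\section{Plumbing, surgery and dimension four}

Theorem~\ref{th:1} answers both questions in the last section of \cite{MP} affirmatively, in every codimension, for weakly nondegenerate metrics in dimension at least five.

The boundary join of $M_1$ and $M_2$ along a submanifold $\Sigma$ of positive codimension is obtained by attaching the product of an interval with the normal disc bundle of $\Sigma$. This uses handles of index at most $\dim\Sigma+1\leq n$. A boundary surgery attaches a ball along a proper subdomain of its boundary, and again needs no handle of index $n+1$. Shrinking the attaching regions gives convergence on all compact sets away from the submanifolds. The heuristic objections in \cite{MP} concern necks which converge to a single model or have negative curvature. Our necks are of neither kind.

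The theorem gives no rate of convergence, and does not allow the conformal infinity to be prescribed near the handles. Nor does it cover $n=3$. In that dimension the barrier of Lemma~\ref{le:model} fails, and so do the handle arguments of \S5 and \S6.3. For $n=2$ the statement is false: a PE $3$-manifold is hyperbolic, hence aspherical, and $S^2\times[0,1]$ is not.

\begin{thebibliography}{99}
\small
\bibitem{Ag} I. Agol, {\it Criteria for virtual fibering}, J. Topol. 1 (2008).
\bibitem{ADH} B. Ammann, M. Dahl and E. Humbert, {\it Smooth Yamabe invariant and surgery}, J. Differential Geom. 94 (2013).
\bibitem{A1} M. Anderson, {\it On the structure of conformally compact Einstein metrics}, Calc. Var. PDE 39 (2010).
\bibitem{A2} M. Anderson, {\it Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).
\bibitem{Ba} R. Bamler, {\it Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. 14 (2012).
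\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, {\it Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).
\bibitem{Bi} O. Biquard, {\it M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).
\bibitem{BR} O. Biquard and Y. Rollin, {\it Wormholes in ACH Einstein manifolds}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem{Bo} C. B\"ohm, {\it Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999).
\bibitem{BD} J. Brock and N. Dunfield, {\it Injectivity radii of hyperbolic integer homology 3-spheres}, Geom. Topol. 19 (2015).
\bibitem{CG} M. Cai and G. Galloway, {\it Boundaries of zero scalar curvature in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999).
\bibitem{CDLS} P. Chru\'sciel, E. Delay, J. Lee and D. Skinner, {\it Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).
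\bibitem{Co} T. Cochran, {\it Embedding 4-manifolds in $S^5$}, Topology 23 (1984).
\bibitem{Cr} G. Craig, {\it Dehn filling and asymptotically hyperbolic Einstein manifolds}, Comm. Anal. Geom. 14 (2006).
\bibitem{DG} A. Donos and J. Gauntlett, {\it Holographic Q-lattices}, JHEP 04 (2014) 040.
\bibitem{EW} J.-H. Eschenburg and M. Wang, {\it The initial value problem for cohomogeneity one Einstein metrics}, J. Geom. Anal. 10 (2000).
\bibitem{FJ} F. T. Farrell and L. E. Jones, {\it Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).
\bibitem{GL} C. R. Graham and J. Lee, {\it Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
\bibitem{Ke} M. Kervaire, {\it Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969).
\bibitem{Ki} D. Kielak, {\it Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).
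\bibitem{L} J. Lee, {\it Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006).
\bibitem{MS} D. Marolf and J. Santos, {\it AdS Euclidean wormholes}, arXiv:2101.08875.
\bibitem{Ma} R. Mazzeo, {\it Elliptic theory of differential edge operators I}, Comm. PDE 16 (1991).
\bibitem{MP} R. Mazzeo and F. Pacard, {\it Maskit combinations of Poincar\'e-Einstein metrics}, Adv. Math. 204 (2006); arXiv:math/0211099.
\bibitem{Mi} J. Millson, {\it On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).
\bibitem{PS} J. Purcell and J. Souto, {\it Geometric limits of knot complements}, J. Topol. 3 (2010).
\bibitem{Sm} S. Smale, {\it On the structure of 5-manifolds}, Ann. of Math. 75 (1962).
\bibitem{Su} D. Sullivan, {\it Hyperbolic geometry and homeomorphisms}, in Geometric Topology, Academic Press (1979).
\bibitem{W1} C. T. C. Wall, {\it Diffeomorphisms of 4-manifolds} and {\it On simply-connected 4-manifolds}, J. London Math. Soc. 39 (1964).
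\bibitem{W2} C. T. C. Wall, {\it Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).
\bibitem{WY} E. Witten and S.-T. Yau, {\it Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999).
\bibitem{Y} {\it Unbounded second Betti numbers of conformally compact Einstein manifolds with uniformly positive Yamabe constants at conformal infinity}, arXiv:2612.24855.
\end{thebibliography}

\end{document}
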